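\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=3.2cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\BdR}{B_{\mathrm{dR}}^+}
\newcommand{\ol}{\overline}
\newcommand{\ee}{\mathbf{e}}

\title[Cubic forms over $p$-adic fields]{A linear bound for systems of cubic forms\\ over $p$-adic fields}
\author{Claude}
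\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that any $r$ cubic forms in at least $150r$ variables over a $p$-adic field have a non-trivial common zero. This is the order of magnitude predicted by Artin, and earlier bounds were quadratic in $r$. The proof studies the denominators of cubic phases by means of the Fargues--Fontaine curve.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Finding $p$-adic zeros of systems of forms is a classical problem, and one that must be faced before the circle method can produce rational points. Let $K$ be a finite extension of $\QQ_p$ and let $F_1,\dots,F_r$ be cubic forms over $K$ in $n$ variables. We ask how large $n$ must be to guarantee that
$$
F_1(\lambda)=\dots=F_r(\lambda)=0
$$
has a non-zero solution $\lambda\in K^n$.

\begin{definition}
A system with no such solution is \emph{anisotropic}. We write $V_K(r)$ for the largest number of variables in an anisotropic system of $r$ cubic forms over $K$.
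\end{definition}

This number is finite, by work of Brauer \cite{brauer}. Taking $r$ copies of the reduced norm of a division algebra of degree $3$, in disjoint sets of variables, one sees that $V_K(r)\geq 9r$. Artin's conjecture predicts equality. This holds when $r=1$, by Dem'yanov \cite{dem} and Lewis \cite{lewis}, and for $K=\QQ_p$ with $p$ large in terms of $r$, by Ax and Kochen \cite{AxK}. It is not always true, since an example of Li gives $V_{\QQ_2}(r)\geq 9r+\lfloor r/3\rfloor$ (see \cite[\S 6.2]{DW}).

The known upper bounds are much larger. For $K=\QQ_p$, Leep and Schmidt \cite{LS} obtained a bound of order $r^4$, and Schmidt \cite{schmidt} obtained $5300r(3r+1)^2$. Dietmann \cite{dietmann} recently reached $127r^2$ for $p\geq 5$. The record belongs to Dietmann and Wooley \cite[Thm.~1.2]{DW}, who prove that $V_{\QQ_p}(r)\leq 26r^2$ for odd $p$ and $V_{\QQ_2}(r)\leq 30r^2$. They discuss linear bounds among the open problems in \cite[\S 6]{DW}.

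\subsection{Local setting}

Our main result determines the order of growth of $V_K(r)$, uniformly in $K$.

\begin{theorem}\label{t:main}
Let $p$ be any prime, let $K/\QQ_p$ be a finite extension and let $r\geq 1$. Then any $r$ cubic forms over $K$ in $n\geq 150r$ variables have a non-trivial common zero in $K^n$. Thus
$$
9r\leq V_K(r)<150r.
$$
\end{theorem}

This improves on \cite{DW} for every $p$ as soon as $r\geq 6$. The primes $2$ and $3$ need no separate treatment. We do not determine the best constant, and we have made little effort to lower $150$.

\subsection{Global setting}

Rydin Myerson \cite{myerson} has proved the Hasse principle for smooth complete intersections of $r$ cubics in at least $25r$ variables. Theorem \ref{t:main} allows the local conditions to be dropped, while keeping the number of variables linear in $r$.

\begin{corollary}\label{c:Q}
Let $X\subset \PP_\QQ^{n-1}$ be a smooth complete intersection of $r$ cubic hypersurfaces, with $n\geq 150r$. Then $X(\QQ)\neq\emptyset$.
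\end{corollary}

Smoothness matters here. Theorem \ref{t:main} does not assert that the zero is non-singular, and we do not improve the bound $30r^2$ that \cite[Thm.~1.1]{DW} gives for arbitrary systems over $\QQ$. Over function fields, on the other hand, no such hypothesis is needed.

\begin{corollary}\label{c:ff}
Let $L$ be a field of transcendence degree $s$ over $\QQ_p$. Then any $r$ cubic forms over $L$ in more than $150\cdot 3^s r$ variables have a non-trivial common zero.
\end{corollary}

\subsection{A few words about the proof}

The arguments in \cite{dietmann, DW} look for a zero modulo a small power of $p$ that can be lifted by Hensel's lemma. We do not use Hensel's lemma. Instead we study $p$-adic divisibility of character sums, in the spirit of Ax \cite{ax}, but to arbitrarily large moduli.

Let $\fo$ be the ring of integers of $\CC_p$, and fix a compatible system of primitive roots of unity $\zeta_{p^m}\in\fo$. Given cubic forms $F_1,\dots,F_r$ over $\ZZ_p$, let $\cR_m$ be the $\fo$-algebra of functions on $\ZZ_p^n$ generated by the \emph{phases}
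$$
\lambda\mapsto \zeta_{p^m}^{\lambda_i}\quad (1\leq i\leq n),\qquad
\lambda\mapsto \zeta_{p^m}^{F_j(\lambda)}\quad (1\leq j\leq r).
$$
Note that $\cR_m\subset \cR_{m+1}$. Let $\mathbf 1_k$ be the indicator function of $p^k\ZZ_p^n$. To write $\mathbf 1_k$ in terms of the linear phases alone one needs the denominator $p^{nk}$. If the system is anisotropic, then the cubic phases bring this down to $p^{3rk+O(1)}$. The following result shows that so large a saving is impossible.

\begin{theorem}\label{t:den}
Assume that $n\geq 150r$. Let $k,m\geq 1$ and $\kappa\geq 0$ be integers such that $p^\kappa\mathbf 1_k\in \cR_m$. Then
$$
\kappa\geq \tfrac{10}{3}rk-3n^2.
$$
\end{theorem}

To prove this we view $\ZZ_p^n$ as the fibre above $z=0$ in the Kummer tower over a polydisc with coordinates $z_1,\dots,z_n$. Each $\lambda_i$ extends to a function on the Fargues--Fontaine curve with a simple pole, so that $F_j(\lambda)$ acquires a triple pole. If this pole were simple, the cubic phases would extend to bounded functions on the tower. The obstruction is governed by $5r$ equations in the residues $z_i$ and the constant terms $u_i$ of the $\lambda_i$. These equations are at least quadratic in $z$ and at most linear in $u$. A dimension count then produces a multiplier $g(z,u)$, of degree at most $n-\frac{10}{3}r$, which annihilates them. Shrinking the polydisc by a factor $p^k$ converts this bound on the degree into a bound on $\kappa$. For forms of degree $d$ one meets equations of bidegree $(2,d-2)$, and our count gives nothing when $d\geq 4$.

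Several ideas are borrowed. Norms on locally constant functions that are preserved by phases are studied by Ophir and de Shalit \cite{OdS} and by Ophir \cite{ophir}. The link between such functions and Tate modules belongs to $p$-adic Fourier theory, for which see \cite{GHH}. Our comparison of two rates of growth resembles Emerton's necessary condition for the existence of an invariant norm \cite{emerton}. The use of flat perfectoid algebras to control colon ideals comes from Andr\'e's work \cite{andre} on the direct summand conjecture. The dimension count starts from the inequality for Hilbert series familiar from Fr\"oberg \cite{froberg}.

In \S\ref{s:ded} we deduce the other results from Theorem \ref{t:den}. The facts that we need about perfectoid rings are gathered in \S\ref{s:recap}, and two elementary lemmas are proved in \S\ref{s:elem}. The cubic phases are treated in \S\ref{s:curve}, and Theorem \ref{t:den} is proved in \S\ref{s:end}.

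\section{Anisotropic systems and denominators}\label{s:ded}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $d=[K:\QQ_p]$. On choosing a basis for $K/\QQ_p$, a system of $r$ cubic forms in $n$ variables over $K$ becomes a system of $dr$ cubic forms in $dn$ variables over $\QQ_p$, with the same zeros. We may therefore assume that $K=\QQ_p$ and that the forms have coefficients in $\ZZ_p$.

Suppose that the system is anisotropic. By compactness there is an integer $c\geq 1$ such that it has no primitive zero modulo $p^c$. Let $k\geq c$. By homogeneity, any $\lambda\in \ZZ_p^n$ at which all of the forms vanish modulo $p^{3k}$ lies in $p^{k-c}\ZZ_p^n$. Conversely, they all vanish modulo $p^{3k}$ on $p^k\ZZ_p^n$. Hence
$$
p^{3rk+cn}\mathbf 1_k(\lambda)=
\prod_{j=1}^r\Bigg(\sum_{0\leq a<p^{3k}}\zeta_{p^{3k}}^{aF_j(\lambda)}\Bigg)
\prod_{i=1}^n\Bigg(\sum_{0\leq b<p^{c}}\zeta_{p^{k}}^{b\lambda_i}\Bigg),
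$$
and this function belongs to $\cR_{3k}$. Theorem \ref{t:den} gives $3rk+cn\geq \frac{10}{3}rk-3n^2$, which is false for large $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:Q}]
By \cite[Thm.~1.2]{myerson}, a smooth complete intersection of $r$ cubics with $n\geq 25r$ has a rational point if it has points over $\mathbb{R}$ and over every $\QQ_p$. The real points exist because the degrees are odd, and the $p$-adic points are supplied by Theorem \ref{t:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ff}]
We follow Lang \cite{lang}. Suppose that over a field $L_0$, for every $r$, any $r$ cubic forms in more than $Cr$ variables have a non-trivial zero. This property passes to algebraic extensions, on choosing a basis as above. Consider $r$ cubic forms in $n>3Cr$ variables over $L_0[T]$, and substitute polynomials of degree at most $D$ for the variables. This yields $r(3D+O(1))$ cubic forms in $n(D+1)$ variables over $L_0$, which have a non-trivial zero once $D$ is large. Thus $L_0(T)$ has the property with $3C$ in place of $C$, and the result follows by induction on $s$.
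\end{proof}

\section{Recap from perfectoid algebra}\label{s:recap}

\subsection{Perfectoid algebras}

Let $v$ be the valuation with $v(p)=1$, and put $|\cdot|=p^{-v(\cdot)}$. For $s\in\QQ$ we write $p^s$ for an element of $\CC_p$ of valuation $s$. A \emph{perfectoid algebra} will mean a $p$-torsion-free $\fo$-algebra $A$ which is perfectoid in the sense of \cite[Def.~3.5]{BMS}. In particular, $A$ is $p$-adically complete. Its tilt $A^\flat$ consists of the compatible systems of $p$-power roots in $A$. For $a\in A^\flat$ and $\alpha\in\ZZ[1/p]_{\geq 0}$ we put $a^{(\alpha)}=(a^\alpha)^\sharp\in A$. Let $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)\in \fo^\flat$, and fix $\varpi\in\fo^\flat$ with $\varpi^\sharp=p$. For any set of variables $z$, the $p$-adic completion $\fo\langle z^{1/p^\infty}\rangle$ of $\fo[z^{1/p^\infty}]$ is a perfectoid algebra. We use the same letters for the variables and for the corresponding elements of the tilt.

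A \emph{point} of a Banach $\CC_p$-algebra is a continuous $\CC_p$-algebra homomorphism to a complete algebraically closed field $\Omega\supset\CC_p$. A non-zero algebra has a point. An element is invertible if it vanishes at no point, and its spectral radius is the maximum of its absolute values at points \cite[Ch.~1]{berk}. A point of $A[1/p]$ maps $A$ to the perfectoid algebra $\fo_\Omega$. We shall use the following facts about a perfectoid algebra $A$.

\begin{itemize}
\item[(P1)] If $a\in A[1/p]$ satisfies $|a|<1$ at every point, then $a\in A$. (See \cite[Lemma 3.21]{BMS}.)
\item[(P2)] A $p$-adically completed tensor product of perfectoid rings is perfectoid. So is the $p$-adic completion of the quotient of $A$ by the ideal generated by all the $E_i^{(1/p^j)}$, for given $E_1,\dots,E_s\in A^\flat$. So is the quotient of a perfectoid ring by its $p$-power torsion. (See \cite[\S 2.1.3 and Prop.~2.1.11]{CS}.)
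\item[(P3)] There is a perfectoid $A$-algebra $\widetilde A$ in which every monic polynomial has a root, and such that $\widetilde A/p^M$ is faithfully flat over $A/p^M$ for all $M\geq 1$. (This is Andr\'e's flatness lemma, in the form \cite[Thm.~7.14]{BS}.)
\end{itemize}

Suppose that $a\in A[1/p]$ satisfies $|a|<1$ at every point where $E_1^\sharp,\dots,E_s^\sharp$ all vanish. We may apply (P1) to the torsion-free quotient furnished by (P2). Since $A$ is open in $A[1/p]$, this shows that
\begin{equation}\label{eq:null}
a\in A+\sum_{i=1}^s E_i^{(1/p^N)}A[1/p]
\end{equation}
for all sufficiently large $N$.

\subsection{Period rings}

Let $\xi=p-[\varpi]$ and let $\BdR(A)$ be the $\xi$-adic completion of $W(A^\flat)[1/p]$. The element $\xi$ is a non-zero-divisor, and it generates the kernel of the surjection $\theta:\BdR(A)\to A[1/p]$ for which $\theta([a])=a^\sharp$. The same is true of $t=\log[\epsilon]$, and
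$$
c_0=\theta(t/\xi)\in\fo
$$
has valuation $1/(p-1)$. Let $B_d(A)$ be the space of global sections of $\mathcal O(d)$ on the Fargues--Fontaine curve of $A[1/p]$. These spaces form a graded ring, functorial in $A$, with a natural homomorphism to $\BdR(A)$. We take the following two facts from \cite[Props.~II.2.2, II.2.3 and II.2.5]{FS}.

\begin{itemize}
\item[(F1)] The map $Y\mapsto\log[Y]$ is an isomorphism onto $B_1(A)$ from the group of $Y\in A^\flat$ such that $Y-1$ is topologically nilpotent. Moreover, $\theta(\log[Y])=\log Y^\sharp$.
\item[(F2)] For $d\geq 2$ there is an exact sequence
$$
0\longrightarrow B_{d-1}(A)\xrightarrow{\ t\ } B_d(A)\xrightarrow{\ \theta\ } A[1/p]\longrightarrow 0.
$$
\end{itemize}

Throughout the paper we put $q=2p$. Then $\exp(qz)$ is a power series over $\ZZ_p$ which converges for $|z|\leq 1$, and $\exp(qz)-1$ is $qz$ times a unit.

\begin{lemma}\label{l:u}
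Let $z,X\in A^\flat$ satisfy $X^\sharp=\exp(qz^\sharp)$, and put
$$
u(z,X)=\theta\left(\frac{\log[X]-q[z]}{\xi}\right).
$$
Then $u(z,X)\in A$. For $\mu\in\ZZ_p$ and $\ell\geq 1$ we have
$$
u(z,X\epsilon^\mu)=u(z,X)+c_0\mu,\qquad u(\varpi^\ell z,X^{p^\ell})\in p^\ell A.
$$
\end{lemma}

\begin{proof}
The series $\exp(-q[z])$ converges in $W(A^\flat)$, and $\theta$ sends $[X]\exp(-q[z])$ to $1$. Hence this product is $1+\xi \tilde u$ for some $\tilde u\in W(A^\flat)$. On taking logarithms modulo $\xi^2$ we find that $u(z,X)=\theta(\tilde u)\in A$. The first formula is clear. Since $\theta((p^\ell-[\varpi]^\ell)/\xi)=\ell p^{\ell-1}$, we also have
$u(\varpi^\ell z,X^{p^\ell})=p^\ell u(z,X)+q\ell p^{\ell-1}z^\sharp$.
\end{proof}

\subsection{A flat cover of the polydisc}\label{s:cover}

Let $R_0=\fo\langle z_1^{1/p^\infty},\dots,z_n^{1/p^\infty}\rangle$. From now on, $A$ denotes a fixed $R_0$-algebra furnished by (P3), and
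$$
\ol A=A/(z_1,\dots,z_n).
$$
By flatness, $z_i$ is a non-zero-divisor on $A/(p^M,z_J)$ whenever $i\notin J$. Here $z_J$ stands for the $z_j$ with $j\in J$. Multiplication by a non-zero-divisor modulo $p$ is injective on a complete torsion-free ring, with closed image and torsion-free cokernel. It follows inductively that $\ol A$ is $p$-torsion-free and $p$-adically complete. Thus $\ol A[1/p]$ is a Banach algebra. It is non-zero by faithful flatness, and we fix one of its points, $\chi$ say.

Choose $q_j\in\fo$ with $q_0=q$ and $q_{j+1}^p=q_j$.

\begin{lemma}\label{l:roots}
For $1\leq i\leq n$ there exists $X_i^0\in A^\flat$, with $(X_i^0)^\sharp=\exp(qz_i)$, such that for all $j\geq 0$ we have
$$
(X_i^0)^{(1/p^j)}=1+q_jw_{i,j},
$$
where $w_{i,j}\in A$ divides $z_i$ and $\chi(w_{i,j})=0$.
\end{lemma}

\begin{proof}
For $j=0$, the element $w_{i,0}$ is $z_i$ times a unit. Since $v(q)\leq p/(p-1)$, the polynomial
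$$
f_j(T)=\frac{(1+q_{j+1}T)^p-1}{q_j}
$$
is monic, with coefficients in $\fo$ and with no constant term. Take $w_{i,j+1}\in A$ to be a root of $f_j(T)=w_{i,j}$. Then it divides $w_{i,j}$. The value of $\chi$ at $1+q_{j+1}w_{i,j+1}$ is a $p$th root of unity. We may divide by this root of unity without changing the shape of the element, since $q_{j+1}$ divides $\zeta_p-1$.
\end{proof}

We end this section with a standard property of regular sequences.

\begin{lemma}\label{l:colon}
Let $z_i=a_ib_i$ in a ring $D$, for $1\leq i\leq n$. Assume that $z_i$ is a non-zero-divisor on $D/(z_J)$ whenever $i\notin J$. If $gb_1\cdots b_n\in(z_1,\dots,z_n)$, then $g\in(a_1,\dots,a_n)$.
\end{lemma}

\begin{proof}
We show by induction on $j$ that multiplication by $b_1\cdots b_j$ defines an injection
$$
D/(a_1,\dots,a_j,z_J)\longrightarrow D/(z_1,\dots,z_j,z_J),
$$
for every $J\subset\{j+1,\dots,n\}$. This is trivial for $j=0$. Assume it for $j$, and let $J\subset\{j+2,\dots,n\}$. Then $z_{j+1}$ is a non-zero-divisor on $D'=D/(a_1,\dots,a_j,z_J)$, and hence so is $b_{j+1}$. Thus multiplication by $b_{j+1}$ embeds $D'/(a_{j+1})$ in $D'/(z_{j+1})$. We compose this with the injection for $j$ and $J\cup\{j+1\}$.
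\end{proof}

\section{Two elementary lemmas}\label{s:elem}

\subsection{A dimension count}

The first lemma supplies our multiplier. It is the source of the constant $150$. Bidegrees will refer to the two sets of variables $Z=(Z_1,\dots,Z_n)$ and $Y=(Y_1,\dots,Y_n)$.

\begin{lemma}\label{l:count}
Let $n\geq 150r$, let $P$ be an integer which is sufficiently large in terms of $n$, and let $1\leq h\leq P/3$. Let $H_1,\dots,H_{5r}\in\CC_p[Z,Y]$ be bihomogeneous, of bidegree $(3h,0)$ for $i\leq 3r$ and of bidegree $(2h,h)$ for $i>3r$. Then there is a non-zero bihomogeneous polynomial $g$, of degree less than $P$ in each $Z_i$ and of total degree at most $(n-\frac{10}{3}r)P$, such that
$$
gH_i\in(Z_1^P,\dots,Z_n^P)\quad\text{for } 1\leq i\leq 5r.
$$
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the polynomial ring modulo $(Z_1^P,\dots,Z_n^P)$, and write $\mathcal M_{\nu,b}$ for its piece of bidegree $(n(P-1)-\nu,b)$. Let $\mathcal K_i\subset \mathcal M$ be the common kernel of $H_1,\dots,H_i$, and put
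$$
K_i(x,y)=\sum_{\nu,b\geq 0}\dim(\mathcal K_i\cap \mathcal M_{\nu,b})\,x^\nu y^b,\qquad
K_0(x,y)=\frac{(1-x^P)^n}{(1-x)^n(1-y)^n}.
$$
These series converge for $0<x,y<1$.

Suppose that the lemma is false. Then $\mathcal K_{5r}\cap\mathcal M_{\nu,b}=0$ whenever $\nu-b\geq \frac{10}{3}rP$. The dimension of a kernel can only go up under specialisation, so this remains true if the $H_i$ are replaced by forms with indeterminate coefficients. We make this replacement. We may then also compare $\mathcal K_{5r}$ with the kernel of the special forms $Z_i^{3h}$, for $i\leq 3r$, and $Z_i^{2h}Y_1^h$, for $3r<i\leq 5r$. The latter kernel is spanned by monomials, and on counting them we obtain
\begin{equation}\label{eq:upper}
K_{5r}(x,y)\leq \frac{(1-x^{3h})^{3r}(1-x^{2h})^{2r}}{(1-x)^n(1-y)^n}.
\end{equation}

In the other direction, multiplication by $H_{i+1}$ preserves $\mathcal K_i$. It maps $\mathcal M_{\nu,b}$ to $\mathcal M_{\nu-3h,b}$ or to $\mathcal M_{\nu-2h,b+h}$, according to its bidegree. By the rank--nullity theorem, we have $K_{i+1}\geq(1-x^{3h})K_i$ in the first case and $K_{i+1}\geq(1-(x^2/y)^h)K_i$ in the second. Thus, if $x^2<y$, then
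\begin{equation}\label{eq:lower}
K_{5r}(x,y)\geq (1-x^{3h})^{3r}\left(1-(x^2/y)^h\right)^{2r}K_0(x,y).
\end{equation}

We now take $x=e^{-5/P}$, $y=e^{-9/P}$ and $\rho=e^{-3/(2P)}$. Only terms with $\nu-b<\frac{10}{3}rP$ occur in $K_{5r}$, whence
$$
K_{5r}(x,y)\leq e^{5r}K_{5r}(\rho x,y/\rho).
$$
We apply \eqref{eq:lower} on the left and \eqref{eq:upper} on the right. For $0<\alpha\leq\beta$ we have $(1-e^{-\alpha})/(1-e^{-\beta})\geq \alpha/\beta$. Hence
$$
\left((1-e^{-5})\,\frac{(1-e^{-13/(2P)})(1-e^{-15/(2P)})}{(1-e^{-5/P})(1-e^{-9/P})}\right)^n
\leq \left(e^5\left(\frac{13}{10}\right)^3 13^2\right)^r.
$$
As $P\to\infty$, the quantity in brackets on the left tends to $\frac{13}{12}(1-e^{-5})$, whose logarithm exceeds $0.0732$. The logarithm of the quantity in brackets on the right is less than $10.92$. Since $150\times 0.0732=10.98$, this is a contradiction.
\end{proof}

\subsection{Interpolation nodes}

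We shall have to recover a polynomial of degree $nP$ from its values, with denominators that are bounded independently of $P$. Let $P=p^L$, and put
\begin{equation}\label{eq:nodes}
l=\lfloor L/3\rfloor,\qquad I=p^{L-l},\qquad \cS=\{1+pj:0\leq j\leq np^l\}.
\end{equation}
Note that $I\cdot\#\cS>nP$.

\begin{lemma}\label{l:nodes}
Assume that $L$ is sufficiently large in terms of $n$. Let $\Omega\supset\CC_p$ be a valued field and let $\upsilon\in\Omega$ with $|\upsilon|<1$. For each $\mu\in\cS$, let $\rho_\mu\in\Omega$ satisfy $\rho_\mu^P=\mu+\upsilon$. Then the elements
$$
\zeta_P^j\rho_\mu\qquad(0\leq j<I,\ \mu\in\cS)
$$
are distinct units. The product of the differences between any one of them and all of the others has valuation at most $2n+1$.
\end{lemma}

\begin{proof}
Write $\zeta=\zeta_P$ and $\delta=v(\zeta_{p^l}-1)$. The $\zeta^j$ with $0\leq j<I$ represent the cosets of the group of $p^l$th roots of unity among the $P$th roots of unity. Hence $v(\zeta^j-\zeta^{j'})<\delta$ for distinct $j,j'$ in this range. If $v(\omega-\zeta^j)<\delta$, then $v(\omega-\zeta^j)$ is unchanged on multiplying $\zeta^j$ by a $p^l$th root of unity, and so
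\begin{equation}\label{eq:coset}
v(\omega^{p^l}-\zeta^{jp^l})=p^l\,v(\omega-\zeta^j).
\end{equation}
The $\zeta^{jp^l}$ run over the $I$th roots of unity. It follows that
\begin{equation}\label{eq:same}
\sum_{j'\neq j}v(\zeta^j-\zeta^{j'})=p^{-l}v(I)=p^{-l}(L-l).
\end{equation}

Next let $\omega$ be a unit with $v(\omega^P-1)<L-l$. Suppose that $v(\omega-\zeta^j)\geq\delta$ for some $j$. Then $v(\omega-\zeta^{j'})=v(\zeta^j-\zeta^{j'})<\delta$ for all $j'\neq j$, and so \eqref{eq:coset} and \eqref{eq:same} give $v(\omega^P-1)\geq L-l$, which is false. Hence \eqref{eq:coset} holds for every $j$, and
$$
\sum_{0\leq j<I}v(\omega-\zeta^j)=p^{-l}v(\omega^P-1).
$$
We apply this with $\omega=\zeta^j\rho_\mu/\rho_{\mu'}$, where $\mu'\neq\mu$. This is permissible, since $v(\omega^P-1)=v(\mu-\mu')\leq 1+l+\log_p n<L-l$. The valuation of the product in the lemma is therefore
$$
p^{-l}\Bigg(L-l+\sum_{\mu'\neq\mu}v(\mu-\mu')\Bigg)\leq p^{-l}\left(L+np^l+v((np^l)!)\right)\leq 2n+1,
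$$
as required.
\end{proof}

\section{Enter the Fargues--Fontaine curve}\label{s:curve}

Let $A$ be as in \S\ref{s:cover}, and let
$$
R=\fo\langle z_1^{1/p^\infty},\dots,z_n^{1/p^\infty},u_1^{1/p^\infty},\dots,u_n^{1/p^\infty}\rangle.
$$
An element of $R$ or $R^\flat$ has \emph{bidegree} $(a,b)$ if each of its monomials has degree $a$ in $z$ and degree $b$ in $u$. If $E\in R^\flat$ has bidegree $(a,b)$, then $E^{(\alpha)}$ has bidegree $(\alpha a,\alpha b)$.

\begin{definition}
A \emph{frame} is a pair $(X,U)$ of $n$-tuples in $A^\flat$ such that
$$
X_i^\sharp=\exp(qz_i),\qquad U_i^\sharp=u(z_i,X_i)\qquad(1\leq i\leq n).
$$
\end{definition}

A frame determines a homomorphism $R\to A$ of $R_0$-algebras, with $u_i^\alpha\mapsto U_i^{(\alpha)}$. We denote it by $g\mapsto g(z,U)$. In $\ol A$ we have $X_i^\sharp=1$, and so $X_i^{(1/p^m)}$ is a $p^m$th root of unity. Hence there is a unique $\CC_p$-algebra homomorphism $\iota_X$, from the locally constant functions $\ZZ_p^n\to\CC_p$ to $\ol A[1/p]$, such that
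$$
\iota_X\big(\lambda\mapsto\zeta_{p^m}^{\lambda_i}\big)=X_i^{(1/p^m)}
$$
for all $i$ and $m$. At any point of $\ol A[1/p]$ there exists $\lambda\in\ZZ_p^n$ such that $X_i$ takes the value $\epsilon^{\lambda_i}$, and then $\iota_X(\phi)$ takes the value $\phi(\lambda)$.

The goal of this section is the following result. It will be important that the polynomials in it do not depend on the frame.

\begin{proposition}\label{p:phase}
Let $m\geq 1$. There exist $\eta=p^{-N}$, with $N\geq 2$, and polynomials $H_1,\dots,H_{5r}\in\fo[z^{1/p^\infty},u^{1/p^\infty}]$, of bidegree $(3\eta,0)$ for $i\leq 3r$ and of bidegree $(2\eta,\eta)$ for $i>3r$, such that
$$
\iota_X(\phi)\in \ol A+\sum_{i=1}^{5r}H_i(z,U)\,\ol A[1/p]
$$
for every frame $(X,U)$ and every $\phi\in\cR_m$.
\end{proposition}

\subsection{Removing polar parts}

Given a Witt vector $G=\sum_{j\geq 0}p^j[G_j]$ and a point, we write $\|G\|=\sup_j|G_j^\sharp|$, the absolute values being taken at that point. This satisfies the ultrametric inequality, and it is not increased on multiplying $G$ by any Witt vector.

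\begin{lemma}\label{l:polar}
To each perfectoid algebra $D$ and each $G\in W(D^\flat)$ one can attach $\sigma(G)\in B_3(D)$ and $\delta(G)\in D[1/p]$, functorially in $(D,G)$, such that $\sigma(0)=0$ and
$$
G-\sigma(G)\in t^2\BdR(D),\qquad \theta\left(\frac{G-\sigma(G)}{t^2}\right)=\delta(G).
$$
Moreover, given $m$ there exists $M$, independent of $(D,G)$, such that $|\delta(G)|<|p|^{m+2}$ at every point where $\|G\|\leq|p|^M$.
\end{lemma}

\begin{proof}
It suffices to treat the universal case, in which $D=\fo\langle T_0^{1/p^\infty},T_1^{1/p^\infty},\dots\rangle$ and $G=\sum_jp^j[T_j]$. By (F2) we can choose $\sigma_1\in B_3(D)$ with $\theta(\sigma_1)=\theta(G)$, and then $\sigma_2\in B_2(D)$ with $\theta(\sigma_2)=\theta((G-\sigma_1)/t)$. Thus $G\equiv\sigma_1+t\sigma_2$ modulo $t^2$. Let $\sigma_0\in B_3(\fo)$ be the image of $\sigma_1+t\sigma_2$ under the map which sends each $T_j$ to $0$. Then $\sigma_0\equiv0$ modulo $t^2$, and we take $\sigma(G)=\sigma_1+t\sigma_2-\sigma_0$.

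The resulting element $\delta(G)\in D[1/p]$ has no constant term. Modulo $p^{m+3}D$ it is a finite linear combination of non-constant monomials, and the last claim follows.
\end{proof}

\subsection{Division by $\xi$}

Let $W_{a,b}$ be the set of $\sum_jp^j[G_j]\in W(R^\flat)$ for which every $G_j$ has bidegree $(a,b)$. The coefficients of a sum of two Witt vectors are polynomials in the $p$-power roots of the coefficients of the summands, and these polynomials are homogeneous of degree $1$. Hence $W_{a,b}$ is a $W(\fo^\flat)$-module. The next result is a form of Scholze's approximation lemma \cite[Lemma 6.5]{scholze}, and we prove it by the division algorithm of Kedlaya and Liu \cite[\S 3.3]{KL}.

\begin{lemma}\label{l:div}
Let $G\in W_{a,b}$ and $M\geq 1$. Then there exist $G^*,G'\in W_{a,b}$, and $E\in R^\flat$ of bidegree $(a,b)$, such that $G=G^*+\xi G'$ and $\|G^*\|\leq|p|^M$ at every point of $R[1/p]$ where $E^\sharp=0$.
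\end{lemma}

\begin{proof}
Put $G^{0}=G$. Given $G^l=[E_l]+pD_l$, define $G^{l+1}=[E_l]+[\varpi]D_l$. All of these lie in $W_{a,b}$, and $G^l-G^{l+1}=\xi D_l$. We take $G^*=G^M$ and $E=E_M$.

Fix a point. If $|E_l^\sharp|>|p|\,\|D_l\|$, then $|E_{l+1}^\sharp|=|E_l^\sharp|>0$ and $\|D_{l+1}\|\leq|E_{l+1}^\sharp|$, so that the same strict inequality holds for $l+1$. Hence, if $E_M^\sharp=0$ at our point, then this inequality fails for all $l<M$. In that case
$$
\|G^{l+1}\|\leq|p|\,\|D_l\|\leq|p|\,\|G^l\|
$$
for all $l<M$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{p:phase}}

We begin by constructing the $H_i$. Let $M$ be as in Lemma \ref{l:polar}. For each $j$ we apply Lemma \ref{l:div} three times in succession, starting from $q^3F_j([z])\in W_{3,0}$, and twice in succession, starting from $q^2\nabla F_j([z])\cdot[u]\in W_{2,1}$. This produces $G_j\in W_{3,0}+W_{2,1}$ such that
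\begin{equation}\label{eq:G}
q^3F_j([z])+\xi q^2\nabla F_j([z])\cdot[u]\equiv G_j\pmod{\xi^3}.
\end{equation}
It also produces $E_1,\dots,E_{5r}\in R^\flat$, of which $3r$ have bidegree $(3,0)$ and $2r$ have bidegree $(2,1)$, such that $\|G_j\|\leq|p|^M$ at every point where all the $E_i^\sharp$ vanish. At these points we have $|\delta(G_j)|<|p|^{m+2}$. Hence \eqref{eq:null} gives
$$
\delta(G_j)\in p^{m+2}R+\sum_{i=1}^{5r}E_i^{(\eta)}R[1/p]\qquad(1\leq j\leq r),
$$
for a suitable $\eta=p^{-N}$ with $N\geq 2$. Let $H_i$ be a polynomial of the same bidegree as $E_i^{(\eta)}$, obtained by truncating this series. If the approximation is close enough, then
\begin{equation}\label{eq:delta}
\delta(G_j)\in p^{m+2}R+\sum_{i=1}^{5r}H_iR[1/p]\qquad(1\leq j\leq r).
\end{equation}

Now fix a frame $(X,U)$ and an index $j$. We continue to write $G_j$ for its image in $W(A^\flat)$. Put $x_i=\log[X_i]\in B_1(A)$. In $\BdR(A)$ we have $x=q[z]+\xi\tilde u$, where $\tilde u\equiv[U]$ modulo $\xi$. Since $F_j$ is a cubic form,
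$$
F_j(x)=q^3F_j([z])+\xi q^2\nabla F_j([z])\cdot\tilde u+\xi^2q\,[z]\cdot\nabla F_j(\tilde u)+\xi^3F_j(\tilde u).
$$
On comparing this with \eqref{eq:G}, we see that
$$
F_j(x)-G_j\in\xi^2\sum_{i=1}^n[z_i]\BdR(A)+\xi^3\BdR(A).
$$
Thus the element $F_j(x)-\sigma(G_j)$ of $B_3(A)$ is divisible by $t^2$ in $\BdR(A)$. Two applications of (F2), followed by (F1), show that
\begin{equation}\label{eq:Y}
F_j(x)-\sigma(G_j)=t^2\log[Y]
\end{equation}
for some $Y\in A^\flat$ such that $Y-1$ is topologically nilpotent. On dividing by $t^2$ and applying $\theta$, we obtain
\begin{equation}\label{eq:logY}
\log Y^\sharp=\delta(G_j)\quad\text{in }\ol A[1/p].
\end{equation}

Let $\cQ$ be the quotient of $\ol A[1/p]$ by the closure of the ideal generated by the $H_i(z,U)$, and let $\cQ_0\subset\cQ$ be the image of $\ol A$. It follows from \eqref{eq:delta} and \eqref{eq:logY} that there exists $a\in A$ such that $\log Y^{(1/p^m)}=p^2a$ in $\cQ$. Write $\psi(\lambda)=\zeta_{p^m}^{F_j(\lambda)}$, and consider
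$$
w=Y^{(1/p^m)}\exp(-p^2a)\,\iota_X(\psi)^{-1}\in\cQ.
$$
Each of the three factors differs from $1$ by a topologically nilpotent element, and the last is a root of unity. Hence $\log w=0$.

We claim that $w=1$ at every point of $\cQ$. At such a point we have $z=0$, so that $G_j=0$ and $\sigma(G_j)=0$. Moreover $X_i=\epsilon^{\lambda_i}$, and so $x_i=\lambda_it$, for some $\lambda\in\ZZ_p^n$. Thus \eqref{eq:Y} becomes $t^3F_j(\lambda)=t^2\log[Y]$. By (F1) and (F2) this means that $Y=\epsilon^{F_j(\lambda)}$. Therefore $Y^{(1/p^m)}=\psi(\lambda)$ and $a=0$ at our point, which proves the claim.

It follows that $w-1$ has spectral radius $0$. In the identity
$$
0=\log w=(w-1)\left(1-\tfrac12(w-1)+\tfrac13(w-1)^2-\cdots\right),
$$
the second factor is then a unit, and so $w=1$. We have shown that
$$
\iota_X(\psi)=Y^{(1/p^m)}\exp(-p^2a)\in\cQ_0.
$$
The linear phases also map to $\cQ_0$, by the definition of $\iota_X$. Hence the whole of $\cR_m$ maps to the ring $\cQ_0$. Since $\ol A$ is open in $\ol A[1/p]$, the sum of $\ol A$ and an ideal is unchanged on replacing the ideal by its closure. This completes the proof. \qed

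\section{Rescaling: proof of Theorem \ref{t:den}}\label{s:end}

Assume that $n\geq 150r$ and $p^\kappa\mathbf 1_k\in\cR_m$. Put
$$
M=nk-\kappa-2n.
$$
We may suppose that $M\geq 1$, since there is nothing to prove otherwise.

\subsection{The multiplier}

Let $\eta$ and $H_1,\dots,H_{5r}$ be as in Proposition \ref{p:phase}. Choose $P=p^L$ so large that $\eta P$ is an integer, the $H_i$ are polynomials in $z^{1/P}$ and $u^{1/P}$, and Lemmas \ref{l:count} and \ref{l:nodes} apply. Lemma \ref{l:count}, with $h=\eta P$, yields a non-zero polynomial
$$
g=\sum_{\beta\in\ZZ_{\geq0}^n}g_\beta(z)\,u^{\beta/P}
$$
of some bidegree $(a,b)$, with
\begin{equation}\label{eq:ab}
a+b\leq n-\tfrac{10}{3}r,
\end{equation}
such that each $gH_i$ lies in the ideal $(z_1,\dots,z_n)$ of $R[1/p]$. Every exponent of every $z_i$ in $g$ is less than $1$. We scale $g$ so that its coefficients lie in $\fo$ and at least one of them is a unit. Proposition \ref{p:phase} now implies that
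\begin{equation}\label{eq:int}
p^\kappa\iota_X(\mathbf 1_k)\,g(z,U)\in\ol A
\end{equation}
for every frame $(X,U)$.

We shall use the following frames. Let $X^0_i$ and $w_{i,j}$ be as in Lemma \ref{l:roots}, and put $u_i^0=u(z_i,X_i^0)\in A$. Recall the notation \eqref{eq:nodes}. For each $i$ and each $\mu\in\cS$, choose $U_{i,\mu}\in A^\flat$ with $U_{i,\mu}^\sharp=u_i^0+c_0p^k\mu$. By Lemma \ref{l:u}, any choice of $\mu_i\in\cS$ and $0\leq j_i<I$ gives a frame
\begin{equation}\label{eq:frames}
X_i=X_i^0\epsilon^{p^k\mu_i},\qquad U_i=U_{i,\mu_i}\epsilon^{j_i}\qquad(1\leq i\leq n).
\end{equation}
For all of these frames we have $X_i^{(1/p^k)}=1+q_kw_{i,k}$. Hence
$$
\iota_X(\mathbf 1_k)=p^{-nk}\Phi_1\cdots\Phi_n,\qquad\text{where }\Phi_i=\sum_{0\leq j<p^k}(1+q_kw_{i,k})^j.
$$
Write $z_i=w_{i,k}s_i$, with $s_i\in A$. We have $q_kw_{i,k}\Phi_i=\exp(qz_i)-1$, and $w_{i,k}$ is a non-zero-divisor in $A$. Thus $\Phi_i$ is $(q/q_k)s_i$ times a unit. Since $v(q/q_k)\leq 2$, it follows from \eqref{eq:int} that
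$$
s_1\cdots s_n\,g(z,U)\in(p^M,z_1,\dots,z_n)A.
$$
On applying Lemma \ref{l:colon} in $A/p^M$, we conclude that
\begin{equation}\label{eq:member}
g(z,U)\in(p^M,w_{1,k},\dots,w_{n,k})A,
\end{equation}
for each of the frames \eqref{eq:frames}.

\subsection{Passing to a small polydisc}

Put $\ell=k+2$. Let $R_0'$ be a copy of $R_0$, with variables $z_i'$, and map $R_0$ to $R_0'$ by sending $z_i$ to $\varpi^\ell z_i'$ on the tilts. Let $A'$ be the $p$-adic completion of $A\otimes_{R_0}R_0'$. Then $A'/p^j$ is flat over $R_0'/p^j$ for all $j$. In particular $A'$ is $p$-torsion-free, and so it is a perfectoid algebra by (P2). As in \S\ref{s:cover}, the ring $\ol{A'}=A'/(z_1',\dots,z_n')$ is $p$-torsion-free and $p$-adically complete. We extend $\chi$ to $A'$ by sending each $z_i'$ and its roots to $0$.

The elements $\omega_i=(X_i^0)^{(1/p^\ell)}\exp(-qz_i')$ of $A'$ satisfy $\omega_i^{p^\ell}=1$. Hence
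$$
\ee=\prod_{i=1}^n\Bigg(p^{-\ell}\sum_{0\leq j<p^\ell}\omega_i^j\Bigg)\in A'[1/p]
$$
is an idempotent, with $\ee\,\omega_i=\ee$ for each $i$. We have $\chi(\ee)=1$ by Lemma \ref{l:roots}, and $p\ee\in A'$ by (P1). Moreover,
$$
\ee\,q_kw_{i,k}=\ee\left(\exp(qp^2z_i')-1\right),
$$
which vanishes in $\ol{A'}[1/p]$. Thus \eqref{eq:member} implies that
\begin{equation}\label{eq:small}
\ee\,g(z,U)\in p^{M-1}\ol{A'}
\end{equation}
in $\ol{A'}[1/p]$.

Choose $\gamma\in\fo$ with $\gamma^P=c_0p^k$, and put $\rho_{i,\mu}=\gamma^{-1}U_{i,\mu}^{(1/P)}$. Then
$$
\rho_{i,\mu}^P=\mu+\upsilon_i,\qquad\text{where }\upsilon_i=\frac{u_i^0}{c_0p^k}.
$$
At any point of $A'[1/p]$ where $\ee=1$, we have $(X_i^0)^{(1/p^\ell)}=\exp(qz_i')$ and $z_i=\varpi^\ell z_i'$. The last part of Lemma \ref{l:u}, applied in $\fo_\Omega$, shows that $|u_i^0|\leq|p|^{\ell}$ there. Since $v(c_0)\leq 1$, it follows that
\begin{equation}\label{eq:ups}
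|\upsilon_i|<1\quad\text{at every point where }\ee=1.
\end{equation}

\subsection{Interpolation and conclusion}

Consider the polynomial
$$
\Gamma(Y_1,\dots,Y_n)=\sum_\beta g_\beta(z')\,Y^\beta,
$$
which has degree at most $nP$ in each variable. Let $\mathcal N_i$ be the family of elements $\zeta_P^j\rho_{i,\mu}$, with $0\leq j<I$ and $\mu\in\cS$. The frames \eqref{eq:frames} correspond to the tuples $\mathbf y\in\mathcal N_1\times\dots\times\mathcal N_n$. Since $g$ is bihomogeneous, we have
$$
g(z,U)=\varpi^{(\ell a)}\gamma^{bP}\,\Gamma(\mathbf y).
$$
The constant on the right has valuation at most $\ell(a+b)\leq k(a+b)+2n$. Hence \eqref{eq:small} yields
\begin{equation}\label{eq:values}
\ee\,\Gamma(\mathbf y)\in p^{M-k(a+b)-2n-1}\ol{A'}
\end{equation}
for every such $\mathbf y$.

By \eqref{eq:ups}, we may apply Lemma \ref{l:nodes} to each $\mathcal N_i$ at each point of the Banach algebra $\ee A'[1/p]$. In particular, the differences between members of $\mathcal N_i$ are invertible in this algebra. Each $\mathcal N_i$ has more than $nP$ members, and so Lagrange interpolation in each variable gives
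$$
\ee\,g_\beta(z')=\sum_{\mathbf y}c_{\beta,\mathbf y}\,\ee\,\Gamma(\mathbf y),
$$
where $c_{\beta,\mathbf y}\in\ee A'[1/p]$ has valuation at least $-n(2n+1)$ at every point. By (P1) we have $c_{\beta,\mathbf y}\in p^{-n(2n+1)-1}A'$. Together with \eqref{eq:values}, this shows that
\begin{equation}\label{eq:final}
p\ee\,g_\beta(z')\in p^{M'}\ol{A'},\qquad\text{where }M'=M-k(a+b)-2n^2-3n-1.
\end{equation}

We claim that $M'<2$. Choose $\beta$ so that $g_\beta$ has a unit coefficient, and let
$$
D=R_0'/(p^2,z_1',\dots,z_n').
$$
This ring is graded by total degree, and it is free over $\fo/p^2$ on the monomials whose exponents are all less than $1$. The element $g_\beta(z')$ is homogeneous, so that its annihilator $\mathfrak a\subset D$ is a homogeneous ideal. One of its coefficients in our basis is a unit, so that $\mathfrak a$ has no component in degree $0$. Thus $\mathfrak a$ lies in the ideal generated by the roots of the $z_i'$.

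If $M'\geq 2$, then \eqref{eq:final} says that $p\ee$ annihilates $g_\beta(z')$ in $\ol{A'}/p^2$. This ring is flat over $D$, whence $p\ee\in\mathfrak a\cdot(\ol{A'}/p^2)$. On applying $\chi$ we obtain $|p|\leq|p|^2$, which is absurd. This proves the claim.

Finally, we recall that $M=nk-\kappa-2n$. The claim and \eqref{eq:ab} give
$$
\kappa>k(n-a-b)-2n^2-5n-3\geq\tfrac{10}{3}rk-3n^2,
$$
which completes the proof of Theorem \ref{t:den}. \qed

\end{document}
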